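\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsthm, amssymb}
\usepackage{amsmath}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\begin{document}
\title{Optimal Separators for Shallow Minor-Free Graphs in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Plotkin, Rao, and Smith, a graph with $n$ vertices and $m$ edges has either a $K_h$-minor of depth $O(\ell\log n)$ or a separator of size $O(n/\ell+\ell h^2\log n)$. Wulff-Nilsen showed how to find one of the two in $O(h\ell m^{1+\epsilon}+h^2n\log n)$ time, for any constant $\epsilon>0$. We reduce the separator size to $O(n/\ell+h\sqrt n)$, which is optimal, and give two deterministic algorithms that achieve this size for all $h$ and $\ell$. The first runs in $O(h^{3+\epsilon}(m+n))$ time, which is linear for fixed $h$ and does not depend on $\ell$. The second is meant for large $h$ and runs in $O(h\min\{h,\ell\}(m+n)^{1+\epsilon})$ time. In particular, a separator of size $O(h\sqrt n)$ in a $K_h$-minor-free graph can be found in $O(\mathrm{poly}(h)n)$ time. Such separators were only recently shown to exist. The best previous linear-time algorithm is randomized, gives size $O(h\log h\sqrt n)$, and takes $O(h^7(m+n))$ time.
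\end{abstract}

\section{Introduction}
A separator of a vertex-weighted graph is a vertex set whose deletion leaves no component with more than a fixed fraction $c<1$ of the total weight. Since separators drive divide-and-conquer algorithms, we want them to be both small and quick to compute.

For planar graphs, Lipton and Tarjan~\cite{LT} obtained size $O(\sqrt n)$ in linear time. Alon, Seymour, and Thomas~\cite{AST} obtained size $O(h^{3/2}\sqrt n)$ for $K_h$-minor-free graphs and conjectured that $O(h\sqrt n)$ is the right bound. Plotkin, Rao, and Smith~\cite{PRS} showed that it is enough to exclude minors whose branch sets have small radius. In $O(mn/\ell)$ time, they find a $K_h$-minor of depth $O(\ell\log n)$ or a separator of size $O(n/\ell+\ell h^2\log n)$. Wulff-Nilsen gave faster implementations~\cite{WN11,WN14}. The main one in~\cite{WN14} takes $O(h\ell m^{1+\epsilon}+h^2n\log n)$ time, and another takes $O(\mathrm{poly}(h)(\sqrt\ell n^{1+\epsilon}+n^{2+\epsilon}/\ell^{3/2}))$ time when $\ell=n^{\Omega(1)}$.

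Recent progress concerns minors of unbounded depth. Bonnet, Korhonen, Le, Li, and Masa\v{r}\'ik~\cite{BKLLM} found separators of size $O(h^{13}\sqrt n)$ in $O(h^{13}n)$ time. Le and Spalding-Jamieson~\cite{LS} improved this to size $O(h\log h\sqrt n)$ in $O(h^7(m+n))$ expected time. The same size can be reached in $O((m+n)^{1+\epsilon})$ time~\cite{KS}; see~\cite[Table~1]{LS}. Le~\cite{Le} obtained size $O(h\sqrt{n\log h})$ in polynomial time and singled out size $O(h\sqrt n)$ in linear time as a major open problem. The conjecture of~\cite{AST} was then proved by Conroy, Le, and Spalding-Jamieson~\cite{CLS} and independently by Lin~\cite{Lin}. Both proofs branch on whether the remaining graph is a vertex expander, and we know of no earlier polynomial-time algorithm that attains their bound for all $h$. It is asked in~\cite{CLS} whether the new technique helps in more general settings, including that of~\cite{PRS}.

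We settle both questions. For all $h$ and $\ell$ and arbitrary vertex weights, we find either a $K_h$-minor of depth $O(\ell\log n)$ or a separator of size
\[
  O(n/\ell+h\sqrt n).
\]
As $h\sqrt n\le n/\ell+\ell h^2$, this removes the logarithm from the size bound of~\cite{PRS}. Neither the size nor the depth can be improved by more than a constant factor. Our first algorithm takes $O(h^{3+\epsilon}(m+n))$ time (Theorem~\ref{Thm:Linear}). Our second takes $O(h\min\{h,\ell\}(m+n)^{1+\epsilon})$ time (Theorem~\ref{Thm:Large}), which on connected graphs is within the main bound of~\cite{WN14} for every $h$ and $\ell$. Both are deterministic. Taking $\ell\ge\sqrt n$ gives size $O(h\sqrt n)$ for $K_h$-minor-free graphs.

Like~\cite{AST,PRS,Le}, we build a clique minor one branch set at a time and discard branch sets that lose contact with the rest of the graph. This is slow because polynomially many sets may be discarded. Our main idea is to let each branch set swallow a $1/\mathrm{poly}(h)$ fraction of the graph at the moment it is joined to the others, so that there are only $\mathrm{poly}(h)$ rounds. The swallowed piece must have a small boundary, and we obtain it from a division of the graph by coarse separators. The quality of these separators affects the number of rounds but not the size of the output. Our second ingredient is a fast deterministic version of the hitting walk theorem of~\cite{CLS,Lin}. We replace optimal transport by a dynamic program over $O(\log h)$ groups of targets, and we test expansion only on the level sets of the functions that this program computes. All proofs are self-contained.

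Section~\ref{sec:Prelim} fixes notation, and Section~\ref{sec:Generic} describes a generic algorithm. In Section~\ref{sec:Coarse}, we use it to compute coarse separators. Section~\ref{sec:Walks} constructs the hitting walks. The two main theorems are proved in Sections~\ref{sec:Boot} and~\ref{sec:Covers}. Optimality and the remaining open problem are discussed in Section~\ref{sec:Concl}.

\section{Preliminaries}\label{sec:Prelim}
Let $G=(V,E)$ be a simple undirected graph with $n$ vertices and $m\ge1$ edges, and put $M=m+n$. For $X\subseteq V$, let $G[X]$ be the induced subgraph and let $N(X)$ be the set of vertices outside $X$ with a neighbor in $X$. Vertex weights are extended to sets by summation. Logarithms are to base $2$, and arithmetic on weights takes unit time. Hidden constants may depend on the constant $\epsilon>0$ but on nothing else.

The graph comes with weights $w(v)\ge0$, scaled so that $w(V)=1$. We call $X$ a \emph{separator} if each component of $G-X$ has weight at most $6/7$. Any other constant is obtained by splitting the heavy components again a constant number of times.

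A \emph{$K_h$-minor of depth $r$} consists of $h$ disjoint vertex sets, any two of them joined by an edge, each inducing a connected subgraph of radius at most $r$. By a \emph{shallow minor} we mean a $K_h$-minor of depth $O(\ell\log n)$. We may assume that $h\ge3$.

For $\sigma\ge h$, a \emph{$\sigma$-algorithm} is a deterministic algorithm that, given $G$, $w$, and an integer $\ell\ge1$, outputs a shallow minor or a separator of size $O(n/\ell+\sigma\sqrt n)$. Our goal is a fast $h$-algorithm.

\begin{lemma}\label{Lem:Range}
To obtain a $\sigma$-algorithm, it suffices to find a shallow minor or a separator of size $O(n/\ell)$ whenever $\ell\le\sqrt n/\sigma$.
\end{lemma}
\begin{proof}
If $\sigma>\sqrt n$, output $V$. Otherwise replace $\ell$ by $\min\{\ell,\lfloor\sqrt n/\sigma\rfloor\}$, which does not increase the depth bound.
\end{proof}

\section{A Generic Algorithm}\label{sec:Generic}
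Assume that $\ell\le\sqrt n/h$. The generic algorithm is given integer \emph{lengths} $\lambda(v)\ge1$, numbers $\mu_0(v)\ge\lambda(v)$ with $\mu_0(V)\le2n$, and a number $t\ge4h$. Define the \emph{mass} of a vertex by
\[
  \mu(v)=\mu_0(v)+\frac{n\deg(v)}{2m}+21n\,w(v).
\]
The total mass $W=\mu(V)$ lies between $23n$ and $24n$. We put
\[
  \tau=\frac{W}{4h},\qquad k=\frac{\tau}{\ell},\qquad \eta=\frac Wt,\qquad \rho=\lceil4\ell\log(2t)\rceil .
\]
Note that $\eta\le\tau$ and $k\ge n/(h\ell)\ge h\ell$.

The algorithm maintains a shrinking set $H\subseteq V$, a set $S$ of separator vertices, and a family $\mathcal B$ of at most $h$ disjoint connected subsets of $V\setminus H$. Each $B\in\mathcal B$ has a \emph{front} $F(B)\subseteq B$.

A \emph{slice} is a pair $(D,L)$ with $L\subseteq D\subseteq H$ such that $\mu(D\setminus L)\le W/2$ and no edge joins $D\setminus L$ to $H\setminus D$. It is \emph{sparse} if $|L|\le\mu(D)/\ell$ and \emph{large} if $\mu(D)\ge\eta$. To \emph{cut} a sparse slice is to remove $D$ from $H$ and add $L$ to $S$.

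\subsection{Layers}
A \emph{potential} is a function $f:H\to\{0,1,2,\ldots\}\cup\{\infty\}$ with $f(v)\le f(u)+\lambda(v)$ for all adjacent $u,v\in H$. For an integer $j$, let
\[
  D_j=\{v\in H: f(v)-\lambda(v)<j\},\qquad U_j=\{v\in H: f(v)\ge j\},\qquad L_j=D_j\cap U_j .
\]
We call $L_j$ a \emph{layer}. We have $D_j\cup U_j=H$, and no edge joins $D_j\setminus L_j$ to $U_j\setminus L_j$. A vertex $v$ lies in at most $\lambda(v)\le\mu(v)$ layers, so the mass of a set is at least the total size of the layers it contains.

For $X\subseteq H$, let $d_X(v)$ be the least total length of the vertices on a path in $G[H]$ from $X$ to $v$, both ends included. This is a potential with $L_1=X$ and $D_j=L_1\cup\dots\cup L_j$. Each vertex of $D_j$ is joined to $X$ by a path in $G[D_j]$ with at most $j$ vertices. The layers are generated in order by a BFS in which $v$ stays for $\lambda(v)$ layers and then releases its unseen neighbors. In particular, $d_X$ can be computed in $O(M)$ time.

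The \emph{search from} $B\in\mathcal B$ generates the layers of $d_X$ for $X=N(B)\cap H$. It stops at the first $j\ge1$ with $\mu(D_j)\ge\tau$ or $|L_j|\le k$. Since $k\ell=\tau$, it stops with $j\le\ell$. We call $B$ \emph{open} if $\mu(D_j)\ge\tau$, and then we write $A(B)=D_j$.

\subsection{The algorithm}
Pseudocode is given in Figure~\ref{fig:generic}. Growing a branch set up to a thin layer goes back to~\cite{AST}, and it was combined with sparse cuts in~\cite{Le}. Line~8 is what keeps the radii small.

\begin{figure}[!ht]
\begin{tabbing}
\quad\=99.\ \=\quad\=\quad\=\quad\=\kill
\>1.\>set $H=V$ and $S=\mathcal B=\emptyset$\\
\>2.\>cut the slice $(D,D)$, where $D=\{v:\mu(v)>\ell\}$\\
\>3.\>repeat\\
\>4.\>\>while $|\mathcal B|<h$ or some set in $\mathcal B$ is not open\\
\>5.\>\>\>if $|\mathcal B|<h$, remove any vertex $v$ from $H$ and add $\{v\}$ to $\mathcal B$, with front $\{v\}$\\
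\>6.\>\>\>else take $B\in\mathcal B$ that is not open, and let its search stop at layer $j$\\
\>7.\>\>\>\>move $D_j$ from $H$ to $B$ and set $F(B)\leftarrow L_j$\\
\>8.\>\>\>\>if $|L_j|\le\mu(B)/\ell$, add $L_j$ to $S$ and delete $B$ from $\mathcal B$\\
\>9.\>\>perform a step
\end{tabbing}
\caption{The generic algorithm. It halts and outputs $S\cup\bigcup_{B\in\mathcal B}F(B)$ as soon as a line ends with $\mu(H)\le\frac34W$.}\label{fig:generic}
\end{figure}

An implementation specifies the \emph{step} in line~9. When a step begins, $\mathcal B$ consists of $h$ open sets, $\mu(H)>\frac34W$, and $\lambda(v)\le\mu(v)\le\ell$ for all $v\in H$. The step must do one of the following.
\begin{enumerate}
\item End the algorithm with an output of its own.
\item Cut a large sparse slice.
\item \emph{Extend} a set $B\in\mathcal B$ that has not been extended before. For this it supplies a large slice $(D,L)$ with $|L|=O(k)$ such that every vertex of $D$ is within $O(\ell\log n)$ edges of $B$ in $G[B\cup D]$. Then $D$ is moved from $H$ to $B$, and $L$ is added to $F(B)$.
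\end{enumerate}

\begin{lemma}\label{Lem:Generic}
At the start of each step, all sets in $\mathcal B$ have radius $O(\ell\log n)$. If the algorithm halts because $\mu(H)\le\frac34W$, its output is a separator of size $O(n/\ell)$. There are $O(t)$ steps, and the time spent outside them is $O(tM)$.
\end{lemma}
\begin{proof}
\emph{Radius.} Line~7 increases the radius of $B$ by at most $j$. Suppose that $B$ survives line~8, and let $\mu(B)$ be its new mass. The layers before $L_j$ have size more than $k\ge|L_j|$, so all $j$ layers have size more than $\mu(B)/\ell$. The old mass was therefore less than $(1-j/\ell)\mu(B)\le e^{-j/\ell}\mu(B)$. Masses lie between $1$ and $W$, so these values of $j$ sum to at most $\ell\ln W$ over the life of $B$. The single extension adds $O(\ell\log n)$.

\emph{Separator.} Let $X=S\cup\bigcup_BF(B)$. Whenever $H$ shrinks, it loses the set $D$ of a slice $(D,L)$, and $L$ enters $X$. Vertices leave $X$ only when a front is replaced in line~7, and then the old set $B$ has no neighbor left in $H$. Hence $N(H)\subseteq X$ throughout. Let $(D,L)$ be the last slice removed. A component of $G-X$ either lies in $H$ or avoids $H\cup L$. In the second case its mass is less than $W/4+\mu(D\setminus L)$. In both cases its mass is at most $\frac34W\le18n$, so its weight is at most $6/7$.

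Each addition to $S$ has size at most $1/\ell$ times the mass of a set that is discarded at the same time. The discarded sets are disjoint, so $|S|\le W/\ell$. The fronts have total size $O(hk)=O(n/\ell)$.

\emph{Time.} Every step but the last removes mass at least $\eta$ from $H$, so there are $O(t)$ steps. On entering the while-loop, we list for each $B$ its edges to $H$, in $O(M)$ total time. When line~5 or~7 creates or enlarges $B$, we build its new list from the edges at the vertices just moved.

To evaluate line~4 when $|\mathcal B|=h$, run the $h$ searches in round-robin fashion, one operation at a time. Stop all of them as soon as one shows that its set $B$ is not open. Each search has its own array of marks, allocated once and cleaned by retracing the search. Such a run costs $O(h)$ times the cost of the search from $B$. The latter cost is linear in the length of the list of $B$ plus $1+\sum_{v\in D_j}(\lambda(v)+\deg(v))$. After line~7, the set $D_j$ and both ends of every listed edge are outside $H$, so they are never charged again. Each such run is also followed by the removal of a vertex in line~7 or~5. Thus these runs cost $O(hM)$ in total.

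Once per step, there is a run in which all sets turn out to be open. Apart from reading its list, a search that stops at layer $j$ then costs $O(1+\sum_{v\in D_{j-1}}(\lambda(v)+\deg(v)))$. This is $O(M/h)$ because $\mu(D_{j-1})<\tau$. Hence such a run costs $O(M)$.
\end{proof}

\subsection{Testing a potential}
We never decide whether $G[H]$ is an expander. We only test the potentials that we compute. Below, $\mu(f\le a)$ denotes the mass of $\{v\in H:f(v)\le a\}$, and similarly for other conditions.

\begin{lemma}\label{Lem:Test}
During a step, let $f$ be a potential whose finite values are $O(n)$. In $O(M)$ time, we can either find a large sparse slice or conclude that, for all integers $a,b$ and all $x\ge\eta$,
\begin{equation}\label{eq:conc}
  \mu(f\le a)\ge x\ \text{ and }\ \mu(f\ge b)\ge x\quad\Longrightarrow\quad b-a<4\ell\log(2W/x).
\end{equation}
In the second case we say that $f$ \emph{passes}. Then $\mu(f\le a)\ge\eta$ implies $\mu(f\ge a+\rho)<\eta$.
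\end{lemma}
\begin{proof}
Compute all the numbers $|L_j|$, $\mu(D_j)$, and $\mu(U_j)$ by bucketing and prefix sums. If some $D\in\{D_j,U_j\}$ has $\eta\le\mu(D)\le W/2$ and $|L_j|\le\mu(D)/\ell$, return $(D,L_j)$.

Suppose that there is no such set. If $\mu(D_j)\ge\eta$ and $\mu(D_{j+2\ell})\le W/2$, then each of $L_{j+1},\ldots,L_{j+2\ell}$ has size more than $\mu(D_j)/\ell$, so $\mu(D_{j+2\ell})>2\mu(D_j)$. Let $a,b,x$ satisfy the hypothesis of~\eqref{eq:conc} and put $s=\lfloor\log(W/x)\rfloor$. Since $\mu(D_a)\ge x$ and $2^sx>W/2$, we get $\mu(D_{a+2\ell s})>W/2$. Symmetrically, $\mu(U_{b-2\ell s})>W/2$. These two sets share a vertex $v$, and $b-2\ell s\le f(v)<a+2\ell s+\lambda(v)$. As $\lambda(v)\le\ell$, this proves~\eqref{eq:conc}.
\end{proof}

\section{Coarse Separators via Reweighting}\label{sec:Coarse}
In this section we give an $h^3$-algorithm. It follows the reweighting approach of~\cite{BKLLM,LS}, whose random construction of a minor comes from~\cite{KL}. We need a version that bounds the depth, allows weights, and is deterministic.

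\subsection{Finding a heavy tree of small depth}
Similar trichotomies, without the depth bound, appear in~\cite{DRSW,LS}.

\begin{lemma}\label{Lem:Center}
Let $\ell\le\sqrt n/h$. There is a number $\Delta=O(\ell\log h)$ such that, given integer lengths $\lambda\ge1$ with $\lambda(V)\le2n$, we can find one of the following in $O(h^2M)$ time: a shallow minor, a separator of size $O(n/\ell)$, or a rooted tree of weight at least $13/21$ in which every path from the root has total vertex length at most $\Delta$.
\end{lemma}
\begin{proof}
Run the generic algorithm with $\mu_0=\lambda$ and $t=4h$, so that $\eta=\tau$. Put $R=2\ell+\rho$ and $\Delta=2R+\rho$. By Lemma~\ref{Lem:Generic}, it suffices to implement a step in $O(hM)$ time. If any test below finds a slice, we cut it and end the step.

Let $\mathcal B=\{B_1,\ldots,B_h\}$, and test the potentials $f_i=d_{N(B_i)\cap H}$. Since $f_i\le2\ell$ on $A(B_i)$, we get $\mu(f_i\ge R)<\tau$. So the set $Y$ of vertices of $H$ with $f_i<R$ for all $i$ has mass more than $\frac34W-h\tau=W/2$.

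For $a=1,\ldots,h$, choose $z_a\in Y\setminus(C_1\cup\dots\cup C_{a-1})$ and put $C_a=\{v\in H:d_{\{z_a\}}(v)\le2R\}$. The choice is possible as long as all earlier sets $C_b$ have mass less than $\tau$.

If $\mu(C_a)\ge\tau$ for some $a$, we stop choosing and test $d_{\{z_a\}}$. If it passes, the vertices with $d_{\{z_a\}}<\Delta$ miss less than $W/4+\tau\le W/3\le8n$ of the mass of $V$. They therefore miss less than $8/21$ of the weight, and we output a shortest path tree on them.

Otherwise we obtain $z_1,\ldots,z_h$. Let $Q_a$ be the union over $i$ of a shortest path in $G[H]$ from $z_a$ to $N(B_i)$. These paths have length less than $R$, and $z_a\notin C_b$ for $b<a$, so the sets $Q_a$ are disjoint. Each $Q_a$ is adjacent to every $B_i$. Thus the sets $B_a\cup Q_a$ form a shallow minor, which we output.
\end{proof}

\subsection{From heavy trees to a minor}
\begin{lemma}\label{Lem:Coarse}
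There is an $h^3$-algorithm with running time $O(h^3M)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{Lem:Range}, applied with a large constant multiple of $h^3$, we may assume that $\ell\le\sqrt n/h$ and $\Delta<\sqrt n/(5h^2)$. Put $\kappa=n/(h\Delta)$.

We compute rooted trees $T_1,\ldots,T_h$. Let $T_i[x]$ be the path in $T_i$ from the root to $x$, and let $p_i(v)$ be the total weight of the vertices $x$ of $T_i$ with $v\in T_i[x]$. The tree $T_i$ is obtained from Lemma~\ref{Lem:Center} with lengths
\[
  \lambda_i(v)=1+\Big\lfloor\kappa\sum_{a<i}p_a(v)\Big\rfloor .
\]
If that lemma returns a minor or a separator, we are done. Otherwise,
\[
  \sum_vp_i(v)\le\sum_vp_i(v)\lambda_i(v)=\sum_{x\in T_i}w(x)\lambda_i(T_i[x])\le\Delta .
\]
By induction, $\lambda_i(V)\le n+\kappa h\Delta=2n$, as Lemma~\ref{Lem:Center} requires. Since $\lambda_i\ge\kappa\sum_{a<i}p_a$, we also have
\begin{equation}\label{eq:cross}
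  \sum_{i<i'}\sum_vp_i(v)p_{i'}(v)\le h\Delta/\kappa=h^2\Delta^2/n .
\end{equation}

Any two of the trees share weight at least $5/21>1/5$. Independently for each pair $e=\{i,j\}$ of indices, pick a common vertex $x_e$ of $T_i$ and $T_j$ with probability proportional to its weight. Then $\Pr[v\in T_i[x_e]]\le5p_i(v)$. A \emph{conflict} is a tuple $(v,i,e,i',e')$ with $i\in e$, $i'\in e'$, $i<i'$, $e\ne e'$, and $v\in T_i[x_e]\cap T_{i'}[x_{e'}]$. By~\eqref{eq:cross}, the expected number of conflicts is at most $25h^4\Delta^2/n<1$.

We find a choice without conflicts by conditional expectations. Let $y_{i,e}(v)$ be the probability that $v\in T_i[x_e]$, given the choices made so far. It is computed for all $v$ by one traversal of $T_i$. We maintain $\sum_{e\ni i}y_{i,e}(v)$ for all $i$ and $v$. To fix $x_e$ for $e=\{i,j\}$, compute
\[
  c_i(v)=\sum_{i'\ne i}\ \sum_{e'\ni i',\,e'\ne e}y_{i',e'}(v)
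\]
and likewise $c_j(v)$, in $O(hn)$ time. Then choose the common vertex $x$ that minimizes $c_i(T_i[x])+c_j(T_j[x])$. This does not increase the expected number of conflicts. All pairs together take $O(h^3n)$ time.

Now consider $e=\{i,j\}$ with $i<j$. As $h\ge3$, the root of $T_j$ lies on $T_j[x_{e'}]$ for some $e'\ne e$, so it does not lie on $T_i[x_e]$. Shorten $T_j[x_e]$ so that it ends just before its first vertex on $T_i[x_e]$. After doing this for all $e$, let the $i$th branch set be the union of the paths taken from $T_i$. These sets are pairwise adjacent and have radius at most $\Delta$. They are disjoint: the two paths for the same pair are disjoint by the shortening, and paths of different trees for different pairs are disjoint because there is no conflict.
\end{proof}

\section{Hitting Walks via Dynamic Programming}\label{sec:Walks}
We now show how to reach all the sets $A(B)$ with only $O(h\ell)$ vertices. Throughout this section, we consider a step of the generic algorithm with $\lambda\equiv1$ and $c_0h\le t\le h^{O(1)}$, where $c_0$ is a large absolute constant. The length of a walk is its number of edges. Put
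\[
  \Lambda=200\ell\lceil\log t\rceil=O(\ell\log h).
\]
We choose $c_0$ so that $\eta\le\tau/2$ and $\eta\Lambda^2\le W\ell^2$. We are also given a set $P\subseteq H$ with $\mu(P)\ge\eta$, in which all walks will start.

\subsection{One walk through a few heavy sets}
The averaging over subsets in the next proof is a dual form of the transport argument in~\cite{CLS,Lin}. The variance bound is a version of a standard fact about vertex expanders~\cite{BHT}.

\begin{lemma}\label{Lem:Walk}
Let $g\ge1$ and let $Y_1,\ldots,Y_g\subseteq H$ each have mass at least $gW/\log^2h$. In $O(g2^gM)$ time, we can find either a large sparse slice or a walk in $G[H]$ of length less than $\Lambda$ that starts in $P$ and meets every $Y_c$.
\end{lemma}
\begin{proof}
For $I\subseteq\{1,\ldots,g\}$ and $v\in H$, let $f_I(v)$ be the minimum of $\Lambda$ and the length of a shortest walk in $G[H]$ from $P$ to $v$ that meets $Y_c$ for all $c\in I$. Each $f_I$ is a potential. For $I\neq\emptyset$,
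\[
  f_I(v)=\min\Big\{\Lambda,\ \min_{c\in I,\ y\in Y_c}\big(f_{I\setminus\{c\}}(y)+\mathrm{dist}_{G[H]}(y,v)\big)\Big\}.
\]
So each $f_I$, with pointers for recovering the walks, is computed in $O(gM)$ time by a BFS whose sources start at different times. Test every $f_I$ with Lemma~\ref{Lem:Test}, and suppose that all of them pass. Let $a_I$ be a median of $f_I$, that is, an integer such that $\mu(f_I\le a_I)$ and $\mu(f_I\ge a_I)$ are both at least $\mu(H)/2>W/4$. It suffices to show that $a_{\{1,\ldots,g\}}<\Lambda$.

Write $\langle p,q\rangle=\sum_{v\in H}\mu(v)p(v)q(v)$, let $\|\cdot\|$ be the corresponding norm, and put $e_I=f_I-a_I$. Let $j\ge1$. If $y=\mu(e_I\ge j)$ is at least $\eta$, then~\eqref{eq:conc} with $x=\min\{y,W/4\}\ge y/4$ gives $y<8W2^{-j/(4\ell)}$. The lower tail is bounded in the same way. Using $1-2^{-1/(4\ell)}\ge1/(8\ell)$, we obtain
\[
  \|e_I\|^2\le\sum_{j=1}^{\Lambda}(2j-1)\big(16W2^{-j/(4\ell)}+2\eta\big)\le2048W\ell^2+2\eta\Lambda^2\le(46\ell)^2W .
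\]

Let $\nu_c$ be the indicator function of $Y_c$ divided by $\mu(Y_c)$. Then $\langle\nu_c,1\rangle=1$ and $\sum_c\|\nu_c\|^2\le(\log^2h)/W$. A walk that ends in $Y_c$ meets $Y_c$, so $f_{I\cup\{c\}}$ and $f_{I\setminus\{c\}}$ agree on $Y_c$. Hence
\begin{equation}\label{eq:med}
  a_{I\cup\{c\}}-a_{I\setminus\{c\}}=\langle\nu_c,\ e_{I\setminus\{c\}}-e_{I\cup\{c\}}\rangle .
\end{equation}

Let $I$ contain each index independently with probability $z\in(0,1)$, and let $\Phi(z)=\mathbb E[a_I]$, a polynomial in $z$. Put $\xi_c=-1/z$ if $c\in I$ and $\xi_c=1/(1-z)$ otherwise. The $\xi_c$ are independent, with mean $0$ and variance $1/(z(1-z))$, and $\mathbb E[\xi_ce_I]=\mathbb E[e_{I\setminus\{c\}}-e_{I\cup\{c\}}]$. By~\eqref{eq:med} and the Cauchy--Schwarz inequality,
\begin{align*}
  \Phi'(z)&=\sum_c\mathbb E\big[a_{I\cup\{c\}}-a_{I\setminus\{c\}}\big]
  =\mathbb E\Big\langle\sum_c\xi_c\nu_c,\ e_I\Big\rangle\\
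  &\le\Big(\frac{\sum_c\|\nu_c\|^2}{z(1-z)}\Big)^{1/2}\cdot46\ell\sqrt W
  \le\frac{46\ell\log h}{\sqrt{z(1-z)}} .
\end{align*}
Integrating over $(0,1)$ gives $a_{\{1,\ldots,g\}}-a_\emptyset\le46\pi\ell\log h$. Finally, $f_\emptyset$ vanishes on $P$, so $a_\emptyset<\rho\le8\ell\lceil\log t\rceil$. Therefore $a_{\{1,\ldots,g\}}<\Lambda$.
\end{proof}

\subsection{Meeting all the sets}
\begin{lemma}\label{Lem:Connect}
In $O(h^{1+\epsilon}M)$ time, we can find either a large sparse slice or $O(h/\log h)$ walks in $G[H]$, each starting in $P$ and of length $O(\ell\log h)$, that together meet $A(B)$ for every $B\in\mathcal B$.
\end{lemma}
\begin{proof}
Assume that $\epsilon\le1/32$. We stop as soon as a slice is found. First test the distance from $P$ in $G[H]$. If it passes, the vertices at distance at least $\rho$ have mass less than $\eta\le\tau/2$. Put $a=\tau/2=W/(8h)$, and note that each vertex of $H$ has mass at most $\ell\le a$. So each $A(B)$ has a subset of mass between $a$ and $2a$ all of whose vertices are within distance $\rho$ of $P$. We call these subsets \emph{targets}. Their total size is $O(n)$.

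We work in phases, each of which retires some targets that have been met. Suppose that $q\ge1$ targets remain at the start of a phase, and let
\[
  g=\big\lfloor\epsilon\sqrt{q/h}\,\log h\big\rfloor .
\]
If $g=0$, then $q=O(h/\log^2h)$, and we finish with one shortest path from $P$ to each remaining target. Otherwise, $g\le g^2\le q/16$ because $\log^2h\le2h$. Hence $s=\lfloor q/(16g)\rfloor$ satisfies $s\ge q/(32g)$. The phase has three parts.

\emph{Overlaps.} While some vertex lies in at least $g$ remaining targets, take a shortest path from $P$ to it and retire those targets. With a counter at each vertex, this takes $O(n)$ time plus the lengths of the paths. If at least $q/2$ targets are retired in this way, the phase ends.

\emph{Groups.} Otherwise we form $g$ disjoint groups of $s$ remaining targets each. To form a group, scan the targets that are not yet in a group. Accept a target if the part of it outside the union $U$ of the earlier members of this group has mass at least $a/2$, and call that part its \emph{private part}. Stop at $s$ members. Suppose that a scan ended with fewer. Then $\mu(U)<2as$, while at least $q/4$ ungrouped targets would each have mass more than $a/2$ inside $U$. Since $qa/8\ge2asg$, some vertex would lie in more than $g$ remaining targets, a contradiction. Forming all groups takes $O(gn)$ time.

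\emph{Walks.} Repeat the following $\lceil s/2\rceil$ times. Let $Y_c$ be the union of the private parts of the remaining members of group $c$. Use Lemma~\ref{Lem:Walk} to find a walk that meets every $Y_c$, and retire from each group exactly one member that it meets. The lemma applies because at least $s/2$ members of each group remain, so
\[
  \mu(Y_c)\ge\frac{sa}4\ge\frac{qW}{1024gh}\ge\frac{gW}{\log^2h}.
\]

A phase retires at least $\min\{q/2,gs/2\}\ge q/64$ targets, so $q$ decreases geometrically and there are $O(\log h)$ phases. Each walk of a phase with $g\ge1$ retires at least $g$ targets, so the phase uses at most $q/g=O(\sqrt{qh}/\log h)$ walks. This sums to $O(h/\log h)$. Each call of Lemma~\ref{Lem:Walk} costs $O(h^\epsilon M\log h)$, and all other work costs $O(M\log^2h)$.
\end{proof}

\section{Optimal Separators via Divisions and Bootstrapping}\label{sec:Boot}
We now combine the pieces. Coarse separators were also used for bootstrapping in~\cite{WN11,WN14}, where they make each iteration cheaper. Here they reduce the number of iterations.

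Let $\ell\le\sqrt n/h$. Put $b=n/(h\ell)$, so that $1\le b\le k$, and put
\[
  \mu_1(v)=1+\frac{n\deg(v)}{2m}+21n\,w(v),
\]
so that $\mu_1(V)=23n$. A set $Z\subseteq V$ is a \emph{division of order $t$} if $|Z|\le tb$ and every component $C$ of $G-Z$ satisfies $|N(C)|\le b$ and $\mu_1(C)\le n/h$. For example, $V$ is a division of order $h\ell$.

\subsection{From a division to a separator}
\begin{lemma}\label{Lem:Refine}
Given a division $Z$ of order $t$, where $h\le t\le h^{O(1)}$, we can find a shallow minor or a separator of size $O(n/\ell)$ with $O(t)$ calls of Lemma~\ref{Lem:Connect} and $O(tM)$ additional time.
\end{lemma}
\begin{proof}
Increasing $t$ by a constant factor, assume that $t\ge c_0h$. Run the generic algorithm with $\lambda\equiv1$, with $\mu_0=1$ outside $Z$, and with $\mu_0=1+n/|Z|$ on $Z$. Then $\mu=\mu_1$ outside $Z$.

Whenever we extend a set, we will make it adjacent to all other sets currently in $\mathcal B$. So if all $h$ sets have been extended when a step begins, they are pairwise adjacent. By Lemma~\ref{Lem:Generic} they form a shallow minor, which we output. Otherwise, let $B$ be a set that has not been extended.

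\emph{The piece.} We construct a large slice $(P,L)$ next to $B$. Start with $P=L=\emptyset$, and visit the vertices $y$ of $A(B)$ layer by layer until $\mu(P)\ge\eta$.
\begin{itemize}
\item If $y\in P$, do nothing.
\item If $y\in Z\setminus P$, add $y$ to both $P$ and $L$.
\item Otherwise, run a BFS from $y$ in $G[H\setminus(Z\cup P)]$ up to the first layer $L'$ with $|L'|\le\mu(D')/\ell$, where $D'$ is the union of the layers so far. Add $D'$ to $P$ and $L'$ to $L$. Add $N(D')\cap Z\cap H$ to both $P$ and $L$.
\end{itemize}
Every visited vertex ends up in $P$, and $\mu(A(B))\ge\tau\ge\eta$. So the process stops, and it takes $O(M)$ time. By construction, no edge joins $P\setminus L$ to $H\setminus P$.

Before the last visit we have $\mu(P)<\eta$, and hence $|P\cap Z|\le\eta|Z|/n\le24b$. Each set $D'$ lies in a single component of $G-Z$. The last visit therefore adds at most $b$ vertices of $Z$ and mass at most $n/h$ outside $Z$. Consequently,
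\[
  \mu(P\setminus L)\le\mu(P\setminus Z)\le\eta+n/h\le2\tau\le W/2
  \qquad\text{and}\qquad |L|\le25b+2\tau/\ell=O(k).
\]

In each BFS, every layer other than the first and the last multiplies the mass reached by more than $e^{1/\ell}$, so there are at most $\ell\ln W+2$ layers. Because of the order of the visits, each visited vertex is within $\ell$ edges of $B$ in $G[B\cup P]$. So all of $P$ is within $O(\ell\log n)$ edges of $B$ in that graph.

\emph{The connections.} Call Lemma~\ref{Lem:Connect} with $P$, which is still part of $H$. If it returns a slice, cut that slice and end the step. Otherwise, for each $B'\in\mathcal B\setminus\{B\}$, take a vertex of $A(B')$ on one of the walks, and join it to $N(B')$ by a path in $G[H]$ with at most $\ell$ vertices. Let $T$ be the vertex set of all the walks and paths. Then $|T|=O(h\ell)=O(k)$, and every vertex of $T$ is within $O(\ell\log h)$ edges of $P$ in $G[P\cup T]$. We extend $B$ by the slice $(P\cup T,L\cup T)$, which makes $B$ adjacent to every $B'$.

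These are valid steps, so Lemma~\ref{Lem:Generic} completes the proof.
\end{proof}

\subsection{From separators to a division}
The division is built in the manner of Frederickson~\cite{Fred}. We include the analysis because the dependence on $h$ matters. The \emph{size} of a graph is its number of vertices and edges.

\begin{lemma}\label{Lem:Boot}
Let $h\le\sigma'\le\sigma\le h^\epsilon\sigma'$. From a $\sigma$-algorithm we obtain a $\sigma'$-algorithm. It calls the $\sigma$-algorithm on subgraphs of $G$ of total size $O(M\log h)$, calls Lemma~\ref{Lem:Connect} $O(h^{2+2\epsilon})$ times, and uses $O(h^{2+2\epsilon}M)$ additional time.
\end{lemma}
\begin{proof}
By Lemma~\ref{Lem:Range}, assume that $\ell\le\sqrt n/\sigma'$. All calls of the $\sigma$-algorithm use this $\ell$, and we are done if one of them finds a minor. Otherwise, for some constant $c\ge1$, a call on a subgraph with $x$ vertices returns a separator of size at most
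\[
  c(x/\ell+\sigma\sqrt x)\le\gamma\sqrt x,\qquad\text{where }\gamma=2ch^\epsilon\sqrt n/\ell .
\]
Put $r=(b/(56\gamma))^2=n/(112ch^{1+\epsilon})^2\le n/h$ and $t=23n/r=O(h^{2+2\epsilon})$. By Lemma~\ref{Lem:Refine}, it suffices to find a division of order $t$. If $r<b$, then $V$ is one. So assume that $b\le r$.

We maintain a set $Z$ and a partition of $V\setminus Z$ into regions $Q$ with $N(Q)\subseteq Z$. Initially $Z=\emptyset$ and $V$ is the only region. The \emph{load} of $Q$ is
\[
  \phi=\mu_1(Q)/r+|N(Q)|/b ,
\]
so $V$ has load $t$. A region with $\phi>1$ is split as follows. Let $G_Q$ consist of the vertices $Q\cup N(Q)$ and the edges with an end in $Q$. It has at most $r\phi$ vertices. Give weight $\mu_1(v)/r$ to each $v\in Q$ and weight $1/b$ to each vertex of $N(Q)$. Compute a separator $X$ of $G_Q$ for these weights and add it to $Z$. We have $|X|\le\gamma\sqrt{r\phi}=b\sqrt\phi/56$.

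Group the components of $G_Q-X$ greedily into two sets $V_1,V_2$, each of weight at most $\frac67\phi$. Then there are $x_1,x_2\in[\frac17,\frac67]$ with $x_1+x_2=1$ such that $V_i$ has weight at most $x_i\phi$. Replace $Q$ by the regions $Q_i=Q\cap V_i$. Since $N(Q_i)\subseteq X\cup(N(Q)\cap V_i)$, the load of $Q_i$ is at most
\[
  \phi_i=x_i\phi+\sqrt\phi/56\le\tfrac78\phi .
\]
So the recursion has $O(\log t)=O(\log h)$ levels. The graphs $G_Q$ on one level are edge-disjoint and have total size $O(M)$.

At the end all loads are at most $1$, which gives the required bounds on the components of $G-Z$. To bound $|Z|$, let $\psi(y)=y-\sqrt y/4$, which is positive and increasing for $y\ge1/7$. Since $\sqrt{x_1}+\sqrt{x_2}\ge1.3$,
\[
  |X|/b+\psi(\phi_1)+\psi(\phi_2)\le\phi+\tfrac3{56}\sqrt\phi-\tfrac{1.3}4\sqrt\phi\le\psi(\phi).
\]
By induction, a region of load at most $y$, where $y\ge1/7$, contributes at most $b\psi(y)$ vertices to $Z$, counting all later splits inside it. Thus $|Z|\le b\psi(t)\le bt$.
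\end{proof}

We arrive at our main result.

\begin{theorem}\label{Thm:Linear}
Let $\epsilon>0$ be a constant. Given a vertex-weighted graph with $n$ vertices and $m$ edges and given $h,\ell\in\mathbb N$, a deterministic algorithm finds, in $O(h^{3+\epsilon}(m+n))$ time, either a $K_h$-minor of depth $O(\ell\log n)$ or a separator of size $O(n/\ell+h\sqrt n)$.
\end{theorem}
\begin{proof}
Start with the $h^3$-algorithm of Lemma~\ref{Lem:Coarse}, and apply Lemma~\ref{Lem:Boot} $\lceil2/\epsilon\rceil$ times to reach an $h$-algorithm. The graphs in all the nested calls have total size $O(M\log^{\lceil2/\epsilon\rceil}h)=O(h^\epsilon M)$. By Lemmas~\ref{Lem:Coarse} and~\ref{Lem:Connect}, the work done on each of them is $O(h^{3+3\epsilon})$ times its size. Now replace $\epsilon$ by $\epsilon/4$.
\end{proof}

\begin{corollary}\label{Cor:Minor}
A separator of size $O(h\sqrt n)$ in a $K_h$-minor-free graph can be found deterministically in $O(h^{3+\epsilon}(m+n))$ time. A separator of size $O(\sqrt{gn})$ in a graph of genus at most $g$, where $1\le g\le n$, can be found in $O(g^{3/2+\epsilon}n)$ time without an embedding.
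\end{corollary}
\begin{proof}
Take $\ell=\lceil\sqrt n\rceil$. A graph of genus at most $g$ has $O(n+g)$ edges and excludes $K_h$ as a minor for some $h=O(\sqrt g)$.
\end{proof}

Since $K_h$-minor-free graphs have $O(nh\sqrt{\log h})$ edges~\cite{Kos}, the first bound is $O(\mathrm{poly}(h)n)$.

\section{Speed-up for Large $h$ using Neighborhood Covers}\label{sec:Covers}
Lemma~\ref{Lem:Connect} solves a new dynamic program for each walk. At the cost of a factor $M^\epsilon$, we can instead find all the walks of a phase together. We use the neighborhood covers of~\cite{ABCP}, and include the short construction.

\begin{lemma}\label{Lem:Cover}
For any constant $\delta>0$, we can compute in $O(M^{1+3\delta})$ time a family of rooted trees in $G[H]$, each of depth $O(\ell/\delta)$, such that any two vertices at distance at most $\ell$ in $G[H]$ lie in a common tree.
\end{lemma}
\begin{proof}
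Let $\mathrm{vol}(C)=\sum_{v\in C}(1+\deg(v))$. Start with $K=H$, and perform passes while $K\ne\emptyset$. A pass sets $H'=H$ and $K'=K$ and repeats the following while $K'\neq\emptyset$. Pick $v\in K'$, and let $C_i$ be the ball of radius $i\ell$ around $v$ in $G[H']$. Find the first $i\ge0$ with
\[
  \mathrm{vol}(C_{i+1})\le M^\delta\mathrm{vol}(C_i)\qquad\text{and}\qquad|C_{i+1}\cap K'|\le M^\delta|C_i\cap K'| .
\]
Each condition fails $O(1/\delta)$ times, so $i=O(1/\delta)$. Output a BFS tree of $C_{i+1}$. Then remove $C_i\cap K'$ from $K$, remove $C_{i+1}$ from $K'$, and remove $C_i$ from $H'$.

For every $u\in K'$, the ball of radius $\ell$ around $u$ in $G[H]$ stays inside $H'$. So when $u$ leaves $K$, this ball lies in the tree just output. The sets $C_i$ of a pass are disjoint, so a pass takes $O(M^{1+\delta})$ time. It removes at least an $M^{-\delta}$ fraction of $K$, so there are $O(M^\delta\log n)$ passes.
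\end{proof}

\begin{lemma}\label{Lem:FastConnect}
Lemma~\ref{Lem:Connect} also holds with running time $O(M^{1+\epsilon})$.
\end{lemma}
\begin{proof}
Compute the trees of Lemma~\ref{Lem:Cover} with $\delta=\epsilon$. We change only the last part of each phase. Let $J=\Lambda/\ell+g=O(\log h)$. Build an acyclic digraph with a source and with nodes $(I,v,j)$ and $(I,T,j)$, where $I\subseteq\{1,\ldots,g\}$, $v\in H$, $T$ is one of the trees, and $0\le j\le J$. It has arcs
\begin{itemize}
\item from the source to $(\emptyset,v,0)$, for $v\in P$;
\item from $(I,v,j)$ to $(I,T,j)$ and from $(I,T,j)$ to $(I,v,j+1)$, for $v\in T$ and $j<J$;
\item from $(I,v,j)$ to $(I\cup\{c\},v,j)$, for $c\notin I$ and $v\in Y_c$.
\end{itemize}
Call a path from the source \emph{complete} if it ends at a node with $|I|=g$. Following the trees turns a complete path into a walk of length $O(J\ell)=O(\ell\log h)$ that starts in $P$ and meets every $Y_c$.

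Conversely, consider a walk of length less than $\Lambda$ that starts in $P$ and meets every $Y_c$. Break it at one vertex of each $Y_c$ and after every $\ell$ edges. This gives at most $J$ parts, and the two ends of each part lie in a common tree, so a complete path exists. Hence, if at some point there is no complete path, a single call of Lemma~\ref{Lem:Walk} must return a slice, and we stop.

During a phase the sets $Y_c$ only shrink, so arcs only disappear. As in a blocking flow computation, we find successive complete paths by depth-first search. We permanently discard every arc that has disappeared or from which the search retreats. The time for a phase is linear in the size of the digraph plus the lengths of the walks. As $2^g\le h^\epsilon\le M^\epsilon$, all phases together take $O(M^{1+5\epsilon})$ time. Now replace $\epsilon$ by $\epsilon/5$.
\end{proof}

This gives our second main result.

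\begin{theorem}\label{Thm:Large}
Let $\epsilon>0$ be a constant. Given a vertex-weighted graph with $n$ vertices and $m$ edges and given $h,\ell\in\mathbb N$, a deterministic algorithm finds, in $O(h\min\{h,\ell\}(m+n)^{1+\epsilon})$ time, either a $K_h$-minor of depth $O(\ell\log n)$ or a separator of size $O(n/\ell+h\sqrt n)$.
\end{theorem}
\begin{proof}
By Lemma~\ref{Lem:Range}, assume that $\ell\le\sqrt n/h$. If $h\le n^\epsilon$, Theorem~\ref{Thm:Linear} gives time $O(M^{1+4\epsilon})$. Otherwise we use Lemma~\ref{Lem:FastConnect} in place of Lemma~\ref{Lem:Connect}.

If $\ell\le h$, apply Lemma~\ref{Lem:Refine} to the division $V$ of order $h\ell$. This takes $O(h\ell M^{1+\epsilon})$ time.

If $\ell>h$, note that $n<h^{1/\epsilon}$, so returning the whole vertex set is an $h^{1/\epsilon}$-algorithm on the subgraphs of $G$. A constant number of applications of Lemma~\ref{Lem:Boot} turns it into an $h$-algorithm. As in the proof of Theorem~\ref{Thm:Linear}, the time is $O(h^{2+3\epsilon}M^{1+\epsilon})=O(h^2M^{1+4\epsilon})$. Finally, replace $\epsilon$ by $\epsilon/4$.
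\end{proof}

\section{Concluding Remarks}\label{sec:Concl}
We have shown that a separator of size $O(n/\ell+h\sqrt n)$ or a $K_h$-minor of depth $O(\ell\log n)$ can be found in linear time for every fixed $h$, with polynomial dependence on $h$.

Known examples show that both bounds are tight up to constant factors. For $5\le h\le\sqrt n$, the term $h\sqrt n$ is needed even when all $K_h$-minors are excluded, as shown by grids and by graphs of genus $\Theta(h^2)$~\cite{GHT}. For the other term and the depth, take a bounded-degree expander with $n_0$ vertices and girth $\Omega(\log n_0)$~\cite{LPS}. Replace each edge by a path of length $s\le n_0^2$, and spread the weight evenly over the original vertices. The resulting graph has $n=\Theta(sn_0)$ vertices, all its separators have size $\Omega(n/s)$, and all its $K_3$-minors have depth $\Omega(s\log n)$. Let $\ell\le\sqrt n/h$. Taking $s$ to be a large multiple of $\ell$ shows that the term $n/\ell$ is needed. Taking $s$ to be a small multiple of $\ell$, which is possible once $\ell$ exceeds a constant, shows that the depth cannot be $o(\ell\log n)$.

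What we have not settled is the dependence of the running time on $h$. For large $h$, the algorithm of~\cite{KS} for minor-free graphs is faster than ours, though its size bound is larger by a factor of $\log h$. Can the optimal size be reached in $O(m+n)$ time, or at least in $O((m+n)^{1+\epsilon})$ time, uniformly in $h$? Our algorithms extend one branch set per step, so this would seem to require handling many of them at once.

\begin{thebibliography}{99}
\bibitem{AST} N. Alon, P. Seymour, and R. Thomas. A separator theorem for nonplanar graphs. \emph{J. Amer. Math. Soc.} 3, 1990.
\bibitem{ABCP} B. Awerbuch, B. Berger, L. Cowen, and D. Peleg. Near-linear time construction of sparse neighborhood covers. \emph{SIAM J. Comput.} 28, 1998.
\bibitem{BHT} S. Bobkov, C. Houdr\'e, and P. Tetali. $\lambda_\infty$, vertex isoperimetry and concentration. \emph{Combinatorica} 20, 2000.
\bibitem{BKLLM} \'E. Bonnet, T. Korhonen, H. Le, J. Li, and T. Masa\v{r}\'ik. Separator theorem for minor-free graphs in linear time. STOC 2026. arXiv:2512.01587.
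\bibitem{CLS} J. Conroy, H. Le, and J. Spalding-Jamieson. $K_h$-minor-free graphs have balanced separators of size $O(h\sqrt n)$. arXiv:2611.00663, 2026.
\bibitem{DRSW} J. Davies, P. Rz\c{a}\.zewski, J. Spalding-Jamieson, and B. Walczak. Revisiting separators in string graphs, region intersection graphs, and induced-minor-free graphs. arXiv:2610.23792, 2026.
\bibitem{Fred} G. N. Frederickson. Fast algorithms for shortest paths in planar graphs, with applications. \emph{SIAM J. Comput.} 16, 1987.
\bibitem{GHT} J. R. Gilbert, J. P. Hutchinson, and R. E. Tarjan. A separator theorem for graphs of bounded genus. \emph{J. Algorithms} 5, 1984.
\bibitem{KS} V. Kolmogorov and J. Spalding-Jamieson. Fast approximation algorithms for balanced edge and vertex separators. arXiv:2603.15782, 2026.
\bibitem{KL} T. Korhonen and D. Lokshtanov. Induced-minor-free graphs: separators, subexponential algorithms, and improved hardness results. SODA 2024.
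\bibitem{Kos} A. V. Kostochka. Lower bound of the Hadwiger number of graphs by their average degree. \emph{Combinatorica} 4, 1984.
\bibitem{Le} H. Le. A separator for minor-free graphs beyond the flow barrier. arXiv:2605.05494, 2026.
\bibitem{LS} H. Le and J. Spalding-Jamieson. Flow-optimal separators for minor-free and induced-minor-free graphs in linear time via follow the regularized leader. arXiv:2611.05756, 2026.
\bibitem{Lin} X. Lin. On separators in $K_h$-minor-free graphs. arXiv:2610.40270, 2026.
\bibitem{LT} R. J. Lipton and R. E. Tarjan. A separator theorem for planar graphs. \emph{SIAM J. Appl. Math.} 36, 1979.
\bibitem{LPS} A. Lubotzky, R. Phillips, and P. Sarnak. Ramanujan graphs. \emph{Combinatorica} 8, 1988.
\bibitem{PRS} S. Plotkin, S. Rao, and W. D. Smith. Shallow excluded minors and improved graph decompositions. SODA 1994.
\bibitem{WN11} C. Wulff-Nilsen. Separator theorems for minor-free and shallow minor-free graphs with applications. FOCS 2011. arXiv:1107.1292.
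\bibitem{WN14} C. Wulff-Nilsen. Faster separators for shallow minor-free graphs via dynamic approximate distance oracles. ICALP 2014. arXiv:1407.6869.
\end{thebibliography}
\end{document}
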